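\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sys}{sys}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\renewcommand{\phi}{\varphi}

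\begin{document}

\title[Arbitrary curves and Dirichlet's theorem]{Equidistribution of
trajectories from arbitrary $C^{1,\alpha}$ curves and Dirichlet's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on any $C^{1,\alpha}$ submanifold of $\R^k$, almost every
point at which Dirichlet's theorem can be improved is either very well
approximable or comes from an eigenvector of a non-scalar integer matrix.
No curvature or non-planarity is assumed. The statement is false for
$C^1$ curves. The method gives a criterion for Birkhoff genericity along
$C^{1,\alpha}$ curves, for any diagonalizable flow on an arithmetic
quotient of a $\Q$-simple group.
\end{abstract}

\maketitle

\section{Introduction}

For $\xi\in\R^k$, $N\in\N$ and $0<\kappa\le1$, consider the following
systems, written with the maximum norm:
\begin{itemize}
\item[(A)] $\abs{q\cdot\xi-p}\le\kappa N^{-k}$ and
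$0<\norm q\le\kappa N$, where $q\in\Z^k$, $p\in\Z$;
\item[(B)] $\norm{q\xi-p}\le\kappa N^{-1}$ and
$0<\abs q\le\kappa N^k$, where $q\in\Z$, $p\in\Z^k$.
\end{itemize}
By Dirichlet's theorem both are soluble when $\kappa=1$. We say that the
theorem \emph{cannot be improved} for $\xi$ if for each $\kappa<1$ there
are infinitely many $N$ for which neither system is soluble. A coarser
measure of approximation is the exponent $\omega(\xi)\ge k$, the supremum
of those $w$ for which $\abs{q\cdot\xi-p}\le\norm q^{-w}$ has infinitely
many solutions. One calls $\xi$ \emph{very well approximable} if
$\omega(\xi)>k$.

Davenport and Schmidt \cite{DS} showed that Dirichlet's theorem cannot be
improved for Lebesgue almost any $\xi$. On curves, results for small
$\kappa$ were obtained in \cite{DS,Baker,KW}, and Shah \cite{Shah} reached
all $\kappa<1$ for analytic curves lying in no hyperplane. His work was
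extended to matrices by P.~Yang \cite{Yang} and to smooth non-degenerate
manifolds by Shah and Yang \cite{SY1}. Solan and Wieser \cite{SW} proved
the corresponding pointwise ergodic theorem for non-degenerate analytic
curves. Affine subspaces and their analytic submanifolds are treated in
\cite{ShiW,KSSY,SY2,SY3}, under conditions on the subspace.

Each of these results starts from a hypothesis on the shape of the
manifold. Here we show that no such hypothesis is needed: it is enough to
know the exponent of the point. Call $\xi$ \emph{arithmetic} if the row
$(1,\xi)$ is an eigenvector of some non-scalar matrix in $M_{k+1}(\Z)$.
Such points lie in countably many proper affine subspaces defined over
number fields. Throughout, $0<\alpha\le1$ and submanifolds have positive
dimension.

\begin{theorem}\label{thm:Dirichlet}
There exists $\eta=\eta(k,\alpha)>0$ such that for almost every point
$\xi$ of any $C^{1,\alpha}$ submanifold of $\R^k$, at least one of the
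following holds:
\begin{enumerate}
\item[i)] Dirichlet's theorem cannot be improved for $\xi$;
\item[ii)] $\omega(\xi)\ge k+\eta$;
\item[iii)] $\xi$ is arithmetic.
\end{enumerate}
If $k+1$ is prime, then iii) can be omitted.
\end{theorem}

Rational hyperplanes show that ii) is needed. Shi and Weiss \cite{ShiW}
found a line in $\R^3$ consisting of badly approximable vectors, so iii)
is needed in general. On a non-degenerate manifold, ii) fails almost
everywhere by the theorem of Kleinbock and Margulis \cite{KM}, and so does
iii). Thus Theorem~\ref{thm:Dirichlet} contains \cite[Theorem~1.1]{Shah}.
It also applies to every other extremal $C^{1,\alpha}$ manifold, and to
manifolds that are only close to being extremal.

\subsubsection{Notation}
Let $n=k+1$, $G=\SL(n,\R)$, $\Gamma=\SL(n,\Z)$, and
\[
\cA=\diag(k,-1,\dots,-1),\qquad a_t=\exp(t\cA),\qquad
u(\xi)=\begin{bmatrix}1&\xi\\0&I_k\end{bmatrix}.
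\]
Let $\mu_G$ be the invariant probability measure on $G/\Gamma$. A
\emph{limit measure} of $x\in G/\Gamma$ is a weak-$*$ limit of
$T^{-1}\int_0^T\delta_{a_tx}\,dt$ along a sequence $T\to\infty$; its mass
may be less than $1$. We call $x$ \emph{generic} if $\mu_G$ is its only
limit measure. Let $I$ be a compact interval.

\begin{theorem}\label{thm:main}
Given $\delta>0$ there exists $\eta=\eta(k,\alpha,\delta)>0$ with the
following property. Let $\phi:I\to\R^k$ be a $C^{1,\alpha}$ curve whose
derivative does not vanish. For almost every $s$ such that $\phi(s)$ is
not arithmetic and $\omega(\phi(s))<k+\eta$, every limit measure $\mu$ of
$u(\phi(s))\Gamma$ satisfies $\mu\ge(1-\delta)\mu_G$.

In particular, $u(\phi(s))\Gamma$ is generic for almost every $s$ such
that $\phi(s)$ is neither arithmetic nor very well approximable.
\end{theorem}

Most of the proof works in the following \emph{general setting}. Let
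$\mathbf G\subset\SL_n$ be a connected $\Q$-group whose Lie algebra is
simple over $\Q$. Let $G=\mathbf G(\R)^0$, with Lie algebra $\fg$, and let
$\Gamma$ have finite index in $G\cap\SL(n,\Z)$. Let $a_t=\exp(t\cA)$, where
$0\ne\cA\in\fg$ is diagonalizable over $\R$, and let $\lambda$ be the
largest eigenvalue of $\ad\cA$. Give $\fg$ a Euclidean norm for which
$\ad\cA$ is self-adjoint and $\fg_\Z=\fg\cap M_n(\Z)$ has covolume $1$. For
a rational subspace $W$, let $p_W$ be the exterior product of a basis of
its integer points.

\begin{theorem}\label{thm:general}
In the general setting, given $\delta>0$ and $M\ge1$ there exists
$\eta>0$ with the following property. Let $\psi:I\to G$ be a
$C^{1,\alpha}$ curve such that the component $E(s)$ of
$\psi'(s)\psi(s)^{-1}$ in the $\lambda$-eigenspace of $\ad\cA$ does not
vanish. Then for almost every $s$, at least one of the following holds:
\begin{enumerate}
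\item[I)] Every limit measure $\mu$ of $\psi(s)\Gamma$ satisfies
$\mu\ge(1-\delta)\mu_G$.
\item[II)] For some arbitrarily large $t$ there exist
$\theta\in[\eta t,t/M]$ and a rational subalgebra $0\ne\fh\ne\fg$ with
\[
\norm{a_\tau\psi(s)p_\fh}\le e^\theta\quad\text{whenever }
\abs{\tau-t}\le M\theta .
\]
\end{enumerate}
\end{theorem}

Condition II) involves only the trajectory of the point, and only
exponential growth rates along it. If for one value of $M$ it fails for
all $\eta>0$, then the point is generic, outside a null set of $s$.

These theorems concern averages over time. Unlike \cite{Shah}, they give no
information along a sequence of times prescribed in advance. For a general
group, II) has to be examined separately; we carry out the analysis for
vectors and for the matrices of \S\ref{sec:variations}.

\subsection{Sketch of the proof of Theorem~\ref{thm:general}}
By H\"older continuity of the derivative, the curve $a_t\psi(I)$ follows
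unipotent orbits on pieces of length $e^{ct}$. Hence limit measures are
invariant under $\exp(\R E)$, and Ratner's theorem applies. It remains to
control the cusp and the singular set. In \cite{Shah,SW} this uses the
linear dynamics of the whole curve, about which we have no information.

We describe both obstructions by one condition, called resonance: some
integral linear form on $\fg$ of moderate size is very small on $E$. We
apply the non-divergence theorem of \cite{KM} with a distorted norm. It
shows that, outside a set of times of small density, every resonance is
accompanied by a much stronger one. Iterating, we reach precision $e^{-ct}$.

At this precision, the resonant forms collected over a time interval of
length proportional to $t$ span a proper subspace. If resonant times have
positive density, the pigeonhole principle gives two distant short
intervals with the same span. The annihilator of that span is the
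subalgebra in II). This is our `Basic Lemma'
(Proposition~\ref{prop:basic}).

The proof of unipotent invariance follows \cite{CE,Shi,SW}. From \cite{SW}
we also take the idea of treating short scales by martingales and long
scales by the Borel--Cantelli lemma. Lemma~\ref{lem:KM} takes the place of
the avoidance principles of \cite{DM,LMMS}.

\subsection{Variations and limits of the result}\label{sec:variations}

\subsubsection{Systems of linear forms}
For an $m\times m'$ matrix $Y$, let $\omega(Y)\ge m'/m$ be the supremum of
those $w$ for which $\norm{Yq-p}\le\norm q^{-w}$ has infinitely many
integer solutions. Put $n=m+m'$, $\cA=\diag(m'I_m,-mI_{m'})$ and
$u(Y)=\left[\begin{smallmatrix}I_m&Y\\0&I_{m'}\end{smallmatrix}\right]$.

\begin{theorem}\label{thm:matrices}
Let $n=m+m'$ be prime. There exists $\eta=\eta(n,\alpha)>0$ such that
almost every point $Y$ of any $C^{1,\alpha}$ submanifold of
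$M_{m,m'}(\R)$ has the following properties. If $\omega(Y)<m'/m+\eta$, then
$\{a_tu(Y)\Z^n:t\ge t_0\}$ is dense in the space of unimodular lattices for
every $t_0$. If $\omega(Y)=m'/m$, then $u(Y)\Z^n$ is generic.
\end{theorem}

By \cite{KW}, density implies that Dirichlet's theorem for the system $Y$
cannot be improved.

\subsubsection{Curves of class $C^1$}
Theorem~\ref{thm:Dirichlet} fails without the H\"older condition.

\begin{theorem}\label{thm:C1}
There exist $f\in C^1([0,1])$ and a set of $s$ of positive measure for
which $\xi=(s,f(s))$ has $\omega(\xi)=2$, and yet for every $\kappa>0$ the
system {\rm(A)} is soluble for all large $N$.
\end{theorem}

\section{Deduction of Theorem~\ref{thm:Dirichlet} from
Theorem~\ref{thm:main}}

By Fubini's theorem in local coordinates, it suffices to consider a curve
$\phi$ as in Theorem~\ref{thm:main}. Take $\delta=1/2$. For almost every
$\xi=\phi(s)$ violating ii) and iii), the lattice $a_tu(\xi)\Z^n$ enters
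every neighbourhood of $\Z^n$ at arbitrarily large times. Since
$\log(N+1)-\log N\to0$, these times can be taken of the form $t=\log N$.
The lattice and its dual then consist of the vectors
\[
(N^k(q\cdot\xi-p),\,N^{-1}q)\quad\text{and}\quad(N^{-k}q,\,N(p-q\xi)).
\]
If the lattice is close enough to $\Z^n$, neither it nor its dual has a
nonzero point in $[-\kappa,\kappa]^n$. This gives i).

Let $n$ be prime and $\omega(\xi)<\infty$, and suppose that
$(1,\xi)J=\zeta(1,\xi)$ with $J$ integral and non-scalar. Let $P$ be the
minimal polynomial of $\zeta$. The entries of $(1,\xi)$ are linearly
independent over $\Q$, so $P(J)=0$. Hence $\deg P>1$ divides $n$, and so
equals $n$. The eigenvalues of $J$ are then simple, which leaves only
countably many $\xi$. \qed

\medskip
We will use the exponent through the following form of Dani's
correspondence \cite{Dani}. Vectors correspond to $m=1$.

\begin{lemma}\label{lem:Dani}
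Suppose that $\omega(Y)<m'/m+\eta$, and put $g=a_tu(Y)$. For all large $t$,
the nonzero vectors of $g\Z^n$, of $\Ad(g)\fg_\Z$, and of their dual
lattices have length at least $e^{-n^2\eta t}$.
\end{lemma}

\begin{proof}
A nonzero vector of $g\Z^n$ shorter than $e^{-m\eta t}$ gives
$0<\norm q<e^{mt}$ and $\norm{Yq-p}<e^{-(m'+m\eta)t}$. This is impossible
for large $t$. By Minkowski's second theorem, $g\Z^n$ therefore has a basis
of vectors of length $\ll e^{(n-1)m\eta t}$. Evaluating a dual vector or an
endomorphism of the lattice on this basis gives the lower bound
$\gg e^{-nm\eta t}$ for its length. Finally, the trace form identifies the
dual of $\fg_\Z$ with a lattice commensurable with $\fg_\Z$.
\end{proof}

\section{Non-divergence and resonances along trajectories}
\label{sec:nondiv}

We work in the general setting, with $\psi$ as in
Theorem~\ref{thm:general}, and put $g_t(s)=a_t\psi(s)$. Implied constants
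may depend on $\psi$, but the constants $c$ and $\eta$ below do not.
Densities of sets of times are taken in $\N$.

\subsection{Approximation by unipotent orbits}

\begin{lemma}\label{lem:local}
There exists $0<c\le\min(1,\lambda/4)$ such that for large $t$, if
$s,s'\in I$ and $\sigma=e^{\lambda t}(s'-s)$ satisfies
$\abs\sigma\le e^{3ct}$, then
\[
g_t(s')=(1+O(e^{-3ct}))\exp(\sigma E(s))g_t(s),\qquad
E(s')=E(s)+O(e^{-3ct}).
\]
\end{lemma}

\begin{proof}
Let $\lambda'$ be the second largest eigenvalue of $\ad\cA$, and
$E=E(s)$. Taylor's formula gives
$g_t(s')g_t(s)^{-1}=\exp(\sigma E+Z)$, where
\[
\norm Z\ll\abs\sigma e^{-(\lambda-\lambda')t}
+\abs\sigma^{1+\alpha}e^{-\alpha\lambda t}.
\]
The function $F(r)=\exp(-r\sigma E)\exp(r(\sigma E+Z))$ satisfies
$F'=(\Ad(\exp(-r\sigma E))Z)F$. As $E$ is nilpotent, it follows that
\[
\exp(\sigma E+Z)\exp(-\sigma E)=1+O((1+\abs\sigma)^{4n}\norm Z)
\]
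whenever the error term is at most $1$. Both assertions follow for small
$c$.
\end{proof}

\subsection{A law of large numbers}
For large $t\in\N$, let $\cF_t^+$ and $\cF_t^-$ be dyadic partitions of $I$
into intervals of length $\asymp e^{-\lambda t-\sqrt t}$ and
$\asymp e^{-\lambda t+\sqrt t}$ respectively.

\begin{lemma}\label{lem:LLN}
For uniformly bounded measurable functions $Y_t$ on $I$,
\[
\frac1T\sum_{t\le T}\bigl(\mathbb E(Y_t\mid\cF_t^+)
-\mathbb E(Y_t\mid\cF_t^-)\bigr)\to0\quad\text{almost everywhere.}
\]
\end{lemma}

\begin{proof}
The terms with indices $t<t'\le T$ are orthogonal when $\cF_{t'}^-$ refines
$\cF_t^+$. This holds unless $t'-t\ll\sqrt T$. So the average has second
moment $O(T^{-1/2})$, which is summable along $T=j^4$. Boundedness takes
care of the remaining $T$.
\end{proof}

For $B\subset I$, let $B^{(t)}$ denote its $e^{-\lambda t}$-neighbourhood.
Call a family of Borel sets $B(t,\ell)\subset I$, $t,\ell\in\N$,
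\emph{sparse} if there is $\beta>0$ such that for all large $t$:
\begin{itemize}
\item $\abs{B(t,\ell)}\ll e^{-\beta\ell}$ for all $\ell$;
\item $\abs{(B(t,\ell)\cap I')^{(t)}}\ll e^{-\beta\ell}\abs{I'}$ for all
$\ell\le t^{1/3}$ and $I'\in\cF_t^-$.
\end{itemize}

\begin{corollary}\label{cor:sparse}
For a sparse family, almost every $s$ has the following two properties.
For large $t$, it lies in no $B(t,\ell)$ with $\ell>t^{1/3}$. For each
$\ell_0$, the set $\{t:s\in\bigcup_{\ell\ge\ell_0}B(t,\ell)\}$ has upper
density $O(e^{-\beta\ell_0})$.
\end{corollary}

\begin{proof}
The first property follows from the Borel--Cantelli lemma. For the second,
apply Lemma~\ref{lem:LLN} to the indicator function of the union of those
atoms of $\cF_t^+$ that meet some $B(t,\ell)$ with
$\ell_0\le\ell\le t^{1/3}$.
\end{proof}

\subsection{Resonances}
We fix a family $\cV$ of representations, with a linear functional $\pi_E$
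on each, in one of two ways.
\begin{enumerate}
\item[(a)] In the general setting, $\cV=\{\fg^*\}$ and $\pi_E(w)=w(E)$.
\item[(b)] In the setting of Theorem~\ref{thm:main}, we have
$\psi=u\circ\phi$, $\lambda=n$ and
$E=\left[\begin{smallmatrix}0&v\\0&0\end{smallmatrix}\right]$ with
$v=\phi'(s)$. Let $e_0,\dots,e_k$ be the standard basis and
$\cV=\{\R^n,(\R^n)^*\}$. Define $\pi_E$ on $\R^n$ by $Ew=\pi_E(w)e_0$, and
on $(\R^n)^*$ by $\pi_E(f)=f(e_0)$.
\end{enumerate}
In both cases $\norm{\pi_E}\asymp1$, we have $\pi_E\circ E=0$, and $\pi_E$
is an eigenvector of $\cA$. Each $V\in\cV$ has its natural lattice $V_\Z$
and Euclidean norm. The covolume of $V_\Z$ is $1$, and $\cA$ is
self-adjoint. Put
\[
D=n^2\ge\dim V,\qquad\epsilon=1/(4D),\qquad L=100D^3.
\]
We say that $(t,s)$ is \emph{resonant at level} $\ell\in\N$ if there exist
$V\in\cV$ and $0\ne w\in V_\Z$ with
\[
\norm{g_t(s)w}<e^{\epsilon\ell}\quad\text{and}\quad
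\abs{\pi_{E(s)}(g_t(s)w)}<e^{-\ell}.
\]
We say that $(t,s)$ is \emph{$(h,y)$-reducible} if there exist $V\in\cV$
and a rational subspace $0\ne W\ne V$ with
\[
\norm{g_t(s)p_W}\le e^h\quad\text{and}\quad
\norm{E(s)g_t(s)p_W}\le e^{-y}.
\]
Here $E(s)$ acts on exterior powers as a derivation. Let $\sys(t,s)$ be the
least length of a nonzero vector in the lattices $g_t(s)V_\Z$, $V\in\cV$.
The next two lemmas pass between resonance and reducibility.

\begin{lemma}\label{lem:coeff}
Let $(t,s)$ be $(h,y)$-reducible, with $h\ge0$ and $\sys(t,s)\ge e^{-h}$.
Then there exist $V'\in\cV$ and a nonempty set $\Xi$ of nonzero vectors of
$V'_\Z$ such that
\[
\norm{g_t(s)z}\ll e^{3D^2h},\qquad
\abs{\pi_{E(s)}(g_t(s)z)}\ll e^{3D^2h-y/2}\qquad(z\in\Xi).
\]
In case {\rm(a)}, the annihilator of $\Xi$ is a subalgebra of $\fg$.
\end{lemma}

\begin{proof}
Write $g=g_t(s)$ and $E=E(s)$. The annihilator $gW^\perp\subset V^*$ has
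the same covolume as $gW$, and nonzero vectors of $gV_\Z^*$ have length
$\gg e^{-(D-1)h}$. By Minkowski's second theorem, $W$ and $W^\perp$ are
spanned by nonzero integer vectors $w$ and $f$ with
$\norm{gw},\norm{gf}\ll e^{D^2h}$. Also $\norm{gp_W}\gg e^{-Dh}$. The map
$gW\to V/gW$ induced by $E$ has norm at most $\norm{Egp_W}/\norm{gp_W}$.
Therefore
\[
\abs{(gf)(Egw)}\ll e^{3D^2h-y}.
\]

In case (b), the left side equals $\abs{\pi_E(gf)\pi_E(gw)}$. We take for
$\Xi$ whichever of $\{f\}$ and $\{w\}$ gives the smaller factor.

In case (a), let $\Xi$ consist of the nonzero forms among
$z(X)=f(Xw)$, $X\in\fg$. They are integral, and $(gz)(X)=(gf)(Xgw)$, which
gives the bounds. Their common kernel is the stabilizer of $W$ in $\fg$.
This subalgebra is proper, because $\fg^*$ is irreducible over $\Q$. Hence
$\Xi$ is nonempty.
\end{proof}

We use the following case of \cite[Proposition~3.2 and Theorem~5.2]{KM}.
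Let $F:\R\to\GL(V)$ be polynomial of degree at most $D$, and let $S$ be an
interval. Suppose that $\sup_{\sigma\in S}\norm{F(\sigma)p_W}\ge1$ for every
rational subspace $W\ne0$. Then
\begin{equation}\label{eq:KM}
\abs{\{\sigma\in S:\norm{F(\sigma)w}<r\text{ for some }0\ne w\in V_\Z\}}
\ll r^{\beta_0}\abs S,
\end{equation}
where $\beta_0>0$ and the implied constant depend only on $D$.

\begin{lemma}\label{lem:KM}
Let $t$ be large, $\ell\le ct$ and $0\le y\le2ct$. Let $B$ be the set of
$s$ for which $(t,s)$ is resonant at level $\ell$ but not
$(\ell,y-\ell)$-reducible. Then for every interval $I'$ of length
$e^{y-\lambda t}$,
\[
\abs{(B\cap I')^{(t)}}\ll e^{-\beta_0\epsilon\ell}\abs{I'}.
\]
\end{lemma}

\begin{proof}
We may assume that $\ell$ is large and that there is $s_0\in B\cap I'$. Put
$g=g_t(s_0)$ and $E=E(s_0)$. For $V\in\cV$, let $P\in\GL(V)$ multiply
$\ker\pi_E$ by $e^{-2\epsilon\ell}$ and its orthogonal complement by
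$e^{(1-\epsilon)\ell}$. Put
\[
F(\sigma)=P\exp(\sigma E)g,\qquad S=[-2e^y,2e^y].
\]
Let $s\in B\cap I'$ have the resonant vector $w\in V_\Z$, and let $\sigma$
be within distance $1$ of $e^{\lambda t}(s-s_0)$. By Lemma~\ref{lem:local}
and the identity $\pi_E\circ E=0$,
\[
\norm{\exp(\sigma E)gw}\ll e^{\epsilon\ell},\qquad
\abs{\pi_E(\exp(\sigma E)gw)}\ll e^{-\ell}.
\]
Hence $\norm{F(\sigma)w}\ll e^{-\epsilon\ell}$, and it remains to check the
hypothesis of \eqref{eq:KM}.

For $W=V$ it holds because $\det P\ge1$. If it fails for a proper $W$, then
the polynomial $\exp(\sigma E)gp_W$ is bounded on $S$ by
$e^{2D\epsilon\ell}=e^{\ell/2}$. Its value and derivative at $0$ then
satisfy $\norm{gp_W}\le e^{\ell/2}$ and $\norm{Egp_W}\ll e^{\ell/2-y}$.
This contradicts $s_0\in B$.
\end{proof}

For $0<\eta\le c/L$, define
\[
\cT_\eta(s)=\{t\in\N:(t,s)\text{ is }(\eta t,ct)\text{-reducible}\}.
\]

\begin{proposition}\label{prop:promote}
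For almost every $s$ and every $0<\eta\le c/L$, the upper density of
\[
\{t\notin\cT_\eta(s):(t,s)\text{ is resonant at some level in }
[\ell_0,\eta t]\}
\]
tends to $0$ as $\ell_0\to\infty$.
\end{proposition}

\begin{proof}
Let $B(t,\ell)$ be the set of Lemma~\ref{lem:KM}, with $y=L\ell$ if
$\ell\le t^{1/3}$ and $y=2ct$ if $t^{1/3}<\ell\le ct$. Let it be empty if
$\ell>ct$. Covering by intervals of length $e^{y-\lambda t}$ shows that
this family is sparse.

Let $\ell_0$ and then $t$ be large. Suppose that $s\notin B(t,\ell)$ for
all $\ell\ge\ell_0$, and that $(t,s)$ is resonant at some level in
$[\ell_0,\eta t]$. By Corollary~\ref{cor:sparse}, it suffices to show that
$t\in\cT_\eta(s)$. Let $\ell$ be the largest such level.

Suppose that $\ell\le t^{1/3}$. Then $(t,s)$ is
$(\ell,(L-1)\ell)$-reducible. It is not resonant at level $2\ell$, so
$\sys(t,s)\ge e^{-3\ell}$. Lemma~\ref{lem:coeff} with $h=3\ell$ gives a
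nonzero lattice vector of length $\ll e^{9D^2\ell}$ on which
$\abs{\pi_E}\ll e^{9D^2\ell-(L-1)\ell/2}$. This is a resonance at level
$40D^3\ell\le\eta t$, contrary to the choice of $\ell$.

Hence $\ell>t^{1/3}$, and $(t,s)$ is $(\ell,2ct-\ell)$-reducible. Thus
$t\in\cT_\eta(s)$.
\end{proof}

\section{Dynamics of linear actions on rational subspaces}

The next result concerns a single trajectory, and holds in both cases (a)
and (b). We fix $s$ and drop it from the notation.

\begin{proposition}[Basic Lemma]\label{prop:basic}
Given $0<\delta<1$ and $M\ge1$, there exists $0<\eta\le c/L$ with the
following property. Suppose that $\sys(t)\ge e^{-\eta t}$ for all large
real $t$, and that $\cT_\eta$ has upper density greater than $\delta$. Then
for some arbitrarily large $t$ there exist $\theta\in[\eta t,t/M]$,
$V\in\cV$ and a rational subspace $0\ne W\ne V$ such that
\begin{gather}
\norm{g_\tau p_W}\le e^\theta\quad\text{for }\abs{\tau-t}\le M\theta,
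\label{eq:flat}\\
\abs{\pi_E(w)}\le e^{-M\theta}\norm w\quad\text{for }w\in g_tW.
\label{eq:near}
\end{gather}
In case {\rm(a)}, $W^\perp$ is a subalgebra of $\fg$.
\end{proposition}

\begin{proof}
Let $\nu\ge1$ bound the absolute values of the eigenvalues of $\cA$ on the
members of $\cV$. Choose an integer $K$, and then $\eta\le c/L$, with
\[
K\ge12\nu D^2M/\delta,\qquad K\ge16\nu DM/c,\qquad7D^2\eta\le K^{-D}.
\]
For large $\tau\in\cT_\eta$, Lemma~\ref{lem:coeff} provides a set
$\Xi_\tau$. On a subset $\cT\subset\cT_\eta$ of upper density greater than
$\delta/2$, these sets lie in the same $V$. Choose a large $T$ for which
$\cT'=\cT\cap[T,2T)$ has at least $\delta T/2$ elements.

For $1\le j\le D$, divide $[T,2T)$ into intervals of length $h_j=T/K^j$.
Let $I_j(\tau)$ be the one containing $\tau$. If $\tau\in\cT'$,
$\tau'\in I_j(\tau)$ and $z\in\Xi_\tau$, then by the choice of $\eta$,
\begin{equation}\label{eq:window}
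\norm{g_{\tau'}z}\le e^{2\nu h_j},\qquad
\abs{\pi_E(g_{\tau'}z)}\le e^{2\nu h_j-cT/2}.
\end{equation}
For $\tau\in\cT'$, let $W_j(\tau)$ be the span of all $\Xi_{\tau'}$ with
$\tau'\in\cT'\cap I_j(\tau)$. By \eqref{eq:window}, the determinant of any
$\dim V$ of the vectors spanning $W_1(\tau)$ is
$O(e^{2\nu Dh_1-cT/2})$. It is an integer, so it vanishes. Thus
\[
V\ne W_1(\tau)\supset W_2(\tau)\supset\dots\supset W_D(\tau)\ne0,
\]
and $W_j(\tau)=W_{j+1}(\tau)$ for some $j<D$.

One value of $j$ serves for at least $\delta T/(2D)$ elements of $\cT'$. At
least $\delta h_j/(2D)$ of these lie in the same interval of length $h_j$.
Choose two of them with $\tau_2-\tau_1\ge\delta h_j/(3D)$, and put
\[
W=W_j(\tau_1)=W_{j+1}(\tau_1)=W_{j+1}(\tau_2),\qquad
\theta=2\nu Dh_{j+1},\qquad t=\frac{\tau_1+\tau_2}2.
\]
Our choices give $\theta\ge\eta t$, $M\theta\le(\tau_2-\tau_1)/2$ and
$M\theta\le cT/8\le t$. By \eqref{eq:window} with index $j+1$, we have
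$\norm{g_{\tau_i}p_W}\le e^\theta$ for $i=1,2$. Since
$\norm{g_\tau p_W}^2$ is convex in $\tau$, \eqref{eq:flat} follows.

Choose a basis of $W$ among its spanning vectors, and let $p$ be the
exterior product of this basis. Then $\norm{g_tp}\gg e^{-2D\eta T}$ by the
bound on $\sys(t)$. The contraction of $g_tp$ with $\pi_E$ is
$O(e^{2\nu Dh_1-cT/2})$ by \eqref{eq:window}. Dividing, we see that the norm
of $\pi_E$ on $g_tW$ is at most $e^{-cT/4}$. This proves \eqref{eq:near}.

Finally, in case (a), $W^\perp$ is an intersection of the subalgebras
$\Xi_\tau^\perp$.
\end{proof}

\begin{corollary}\label{cor:vectors}
In case {\rm(b)}, given $0<\delta<1$ there exists $0<\eta\le c/L$ such that
if $\sys(t)\ge e^{-\eta t}$ for all large $t$, then $\cT_\eta$ has upper
density at most $\delta$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:basic} with $M=n+1$. For $0<r<n$, the
eigenvalues of $\cA$ on $\bigwedge^rV$ are nonzero integers. So
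\eqref{eq:flat} would give $\norm{g_tp_W}\le2e^{-n\theta}$. By Minkowski's
theorem, $\sys(t)\ll e^{-n\theta/(n-1)}$. As $\theta\ge\eta t$, this is
impossible for large $t$.
\end{proof}

\begin{corollary}\label{cor:matrices}
Consider case {\rm(a)} in the setting of Theorem~\ref{thm:matrices}, with
$g_t=a_tu(Y)$. Given $0<\delta<1$ there exists $0<\eta\le c/L$ such that if
$\omega(Y)<m'/m+\eta/n^2$, then $\cT_\eta$ has upper density at most
$\delta$.
\end{corollary}

\begin{proof}
Take $M$ large in terms of $n$, and $\eta$ from
Proposition~\ref{prop:basic}. If the assertion fails, then by
Lemma~\ref{lem:Dani} that proposition gives $t$, $\theta$ and
$\fh=W^\perp$, with $\theta$ arbitrarily large. Call a quantity
\emph{moderate} if it is at most $e^{C\theta}$, and \emph{small} if it is
at most $e^{(C-M)\theta}$, for some $C$ depending only on $n$. Call a
rational subspace moderate if it is spanned by moderate integer vectors.
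By Cramer's rule, the kernel and image of a moderate integer matrix are
moderate, and a vector with small image is at small distance from the
kernel.

By Lemma~\ref{lem:Dani}, we can choose $g\in g_t\Gamma$ with $g^{\pm1}$
moderate. Then $\fh$ is moderate. By \eqref{eq:flat} and duality, the
components of $gp_\fh$ with nonzero eigenvalue are small, so $\cA gp_\fh$
is small. By \eqref{eq:near}, $E$ is at small distance from $\Ad(g)\fh$.
The normalizer $\fn\supset\fh$ is a proper subalgebra, and it is the kernel
of $X\mapsto p_\fh\otimes Xp_\fh-Xp_\fh\otimes p_\fh$. Hence $\fn$ is
moderate, and it contains real elements $A_1$ and $E_1$ for which
$gA_1g^{-1}-\cA$ and $gE_1g^{-1}-E$ are small.

We claim that $\fn$ preserves no moderate rational subspace $U\subset\R^n$
of dimension $0<r<n$. Otherwise $gp_U$ is an eigenvector of $gA_1g^{-1}$.
So it lies in an eigenspace of $\cA$, up to a small error. The eigenvalues
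of $\cA$ on $\bigwedge^r\R^n$ are integers of size at most $n^2$, and they
are congruent to $-rm\not\equiv0$ modulo $n$. At one of the two times
$\tau=t\pm M\theta/(2n^2)$, the lattice $g_\tau\Z^n$ therefore has a
sublattice of rank $r$ and covolume at most $e^{(C-M/(2n^2))\theta}$. For
large $M$ this contradicts Lemma~\ref{lem:Dani}, since
$\tau\in[t/2,2t]$ and $\theta\ge\eta t$.

Let $\mathcal R$ be the associative algebra with unit generated by $\fn$.
It is moderate, and so are its commutant and its radical, the latter being
the kernel of the trace form on $\mathcal R$. The claim, applied to the
span of the images of the radical, shows that the radical is zero.

Suppose that the commutant contains a non-scalar matrix $J$, which we may
take integral and moderate. If its characteristic polynomial has an
irreducible factor $P$ of degree less than $n$, then $P(J)\ne0$ because $n$
is prime, and $\ker P(J)$ contradicts the claim. So the characteristic
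polynomial is irreducible, and its discriminant is a nonzero integer. Hence
$J$ has simple eigenvalues and moderate spectral projections. As $E_1$
commutes with $J$, its norm is at most a moderate multiple of its spectral
radius. The $n$-th power of this radius is small, because $E$ is nilpotent.
For large $M$ this contradicts $E\ne0$.

Thus the commutant consists of scalars, and $\fn_\C$ acts irreducibly on
$\C^n$. It is therefore semisimple, and it is simple because $n$ is prime.
There are finitely many conjugacy classes of such subalgebras. For each of
them, the characteristic polynomials of its elements form a closed set,
namely the image of a Cartan subalgebra under a proper map. So for large
$\theta$, the algebra $\fn_\C$ contains a conjugate of $\cA$.

Suppose that a simple Lie algebra acts irreducibly and has a semisimple
element with exactly two eigenvalues. Then the representation is an
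exterior power of the standard representation of a special linear algebra,
the standard representation of a symplectic or even orthogonal algebra, or
a spin or half-spin representation; see \cite[\S3]{Serre} and
\cite[1.3.9]{Deligne}. In prime dimension $n$, this list leaves only
$\mathfrak{sl}(n,\C)$ itself. This contradicts $\fn\ne\fg$.
\end{proof}

\section{Ratner's theorem and time spent near singular sets}

\subsection{Invariance under a unipotent flow}

\begin{proposition}\label{prop:invariant}
For almost every $s$, every limit measure of $\psi(s)\Gamma$ is invariant
under $\{a_t\}$ and under $\exp(\R E(s))$.
\end{proposition}

\begin{proof}
Invariance under $a_t$ is clear. Let $f$ range over a countable dense
subset of $C_c(G/\Gamma)$, let $r\in\Q$, and put
\[
Y_t(s)=\int_0^1\bigl(f(\exp(rE(s))g_{t+\tau}(s)\Gamma)
-f(g_{t+\tau}(s)\Gamma)\bigr)\,d\tau.
\]
By Lemma~\ref{lem:local}, $Y_t-\mathbb E(Y_t\mid\cF_t^+)\to0$ uniformly. On
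an atom of $\cF_t^-$ containing $s_0$, write
$\sigma=e^{\lambda t}(s-s_0)$ and
$f_\tau(\sigma)=f(a_\tau\exp(\sigma E(s_0))g_t(s_0)\Gamma)$. The same lemma
gives
\[
Y_t(s)=\int_0^1\bigl(f_\tau(\sigma+re^{-\lambda\tau})-f_\tau(\sigma)\bigr)
\,d\tau+o(1).
\]
Here $\sigma$ runs over an interval of length $\asymp e^{\sqrt t}$, so
$\mathbb E(Y_t\mid\cF_t^-)\to0$ uniformly. Now Lemma~\ref{lem:LLN} gives
$T^{-1}\sum_{t\le T}Y_t\to0$ almost everywhere.
\end{proof}

Fix such an $s$, put $E=E(s)$, and let $\mu$ be a limit measure. Let $S_E$
be the set of $g\Gamma$ for which $\Ad(g^{-1})E$ lies in a proper rational
subalgebra. By Ratner's theorem \cite{Ratner}, each ergodic
$\exp(\R E)$-invariant probability measure is the homogeneous measure on a
closed set $gH\Gamma/\Gamma$, where $H$ is connected and its Lie algebra
contains $\Ad(g^{-1})E$. This Lie algebra is rational
\cite[Proposition~3.2]{Shah91}. Every ergodic component other than $\mu_G$
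is therefore carried by $S_E$, and
\begin{equation}\label{eq:Ratner}
\mu\ge\mu((G/\Gamma)\smallsetminus S_E)\,\mu_G.
\end{equation}

\subsection{Applying the Basic Lemma}
With $\nu$ as in the proof of Proposition~\ref{prop:basic}, let $K_\ell$ be
the set of $g\Gamma$ for which no $V\in\cV$ and $0\ne w\in V_\Z$ satisfy
\[
\norm{gw}<e^{\epsilon\ell-\nu},\qquad\abs{\pi_E(gw)}<e^{-\ell-\nu}.
\]
By Mahler's criterion $K_\ell$ is compact. If
$g_\tau(s)\Gamma\notin K_\ell$, then $(\lfloor\tau\rfloor,s)$ is resonant
at level $\ell$.

\begin{proposition}\label{prop:mass}
For almost every $s$, the following holds. If $\cT_\eta(s)$ has upper
density at most $\delta$ for some $0<\eta\le c/L$, then every limit measure
$\mu$ of $\psi(s)\Gamma$ has mass at least $1-\delta$. In case {\rm(a)},
moreover, $\mu\ge(1-\delta)\mu_G$.
\end{proposition}

\begin{proof}
Proposition~\ref{prop:promote} gives
$\liminf_{\ell\to\infty}\mu(K_\ell)\ge1-\delta$. In case (a), a point
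$g\Gamma\in S_E$ has a nonzero integral form $w$ with $\pi_E(gw)=0$, so it
lies in only finitely many $K_\ell$. Hence $\mu(K_\ell\cap S_E)\to0$, and
\eqref{eq:Ratner} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We may assume $\delta<1$. Use case (a), and take $\eta$ from
Proposition~\ref{prop:basic}.

Suppose that $\sys(t,s)<e^{-\eta t}$ for arbitrarily large $t$. The trace
form then gives $0\ne X\in\fg_\Z$ with
$\norm{\Ad(g_t(s))X}\ll e^{-\eta t}$. The inequality in II) holds for
$\fh=\R X$ and $\theta=\eta t/(2\lambda M)$.

Otherwise, either Proposition~\ref{prop:mass} gives I), or
Proposition~\ref{prop:basic} applies. In the latter case $\fh=W^\perp$
satisfies II), because $\norm{gp_{W^\perp}}=\norm{gp_W}$ for $g\in G$. It
remains to replace $\eta$ by $\min(\eta,\eta/(2\lambda M))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matrices}]
By Fubini's theorem we may consider a curve with nonvanishing derivative.
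Combine Corollary~\ref{cor:matrices} with Proposition~\ref{prop:mass}.
Taking $\delta=1/2$ gives density, and letting $\delta\to0$ gives
genericity.
\end{proof}

\subsection{Singular sets coming from number fields}
For the rest of this section we are in the setting of
Theorem~\ref{thm:main}, and use case (b). The obstruction in the next lemma
is the one met in \cite{ShiW,SY2}; for the use of recurrence, compare
\cite{Mozes}.

\begin{lemma}\label{lem:field}
Let $\mu$ be a finite $\{a_t\}$-invariant measure. For $\mu$-almost every
$g\Gamma\in S_E$ there is a non-scalar $J\in M_n(\Z)$ such that $gJg^{-1}$
commutes with $E$.
\end{lemma}

\begin{proof}
Let $\fh$ be the smallest rational subalgebra containing $\Ad(g^{-1})E$. It
is unchanged when $g$ is replaced by $a_tg$, and $\norm{gp_\fh}$ is a
measurable function of $g\Gamma$. By Poincar\'e recurrence we may assume
that, in each direction of time, $\norm{a_tgp_\fh}$ does not tend to
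infinity and $a_tg\Gamma$ does not diverge.

Then $a_t$ fixes $gp_\fh$. So the normalizer $\fn$ of $\fh$ is a proper
rational subalgebra containing $\Ad(g^{-1})\cA$ and $\Ad(g^{-1})E$. If $\fn$
preserved a rational subspace $0\ne U\ne\R^n$, then $gp_U$ would be an
eigenvector of $\cA$ with nonzero eigenvalue, and $a_tg\Gamma$ would diverge
in one direction. Thus $\fn$ is irreducible over $\Q$.

If no $J$ as in the statement exists, then
$\mathfrak l=\Ad(g)\fn$ is absolutely irreducible. Decompose
$\mathfrak l=\mathfrak l_-\oplus\mathfrak l_0\oplus\mathfrak l_+$ under
$\ad\cA$. The subspace $\R e_0+\mathfrak l_-e_0$ is $\mathfrak l$-invariant,
so $\mathfrak l_-$ is the whole negative eigenspace of $\ad\cA$. By duality,
$\mathfrak l_+$ is the whole positive eigenspace. These two generate $\fg$,
a contradiction.
\end{proof}

We use the Hilbert--Schmidt norm on matrices. Write
$X=\left[\begin{smallmatrix}x&b\\y&Z\end{smallmatrix}\right]$, where $x$ is
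a scalar, and put
\[
\rho(X)=\max\bigl(\norm{[E,X]},\ \norm{[E,[E,X]]}^{1/2}\bigr).
\]
We have
\[
[E,X]=\begin{bmatrix}vy&vZ-xv\\0&-yv\end{bmatrix},\qquad
[E,[E,X]]=-2(vy)E.
\]
Hence $\norm y\ll\rho(X)$. Conjugation by $a_\tau$ multiplies $b$ by
$e^{n\tau}$ and $y$ by $e^{-n\tau}$, and it changes $\rho$ by a factor of at
most $e^{n\abs\tau}$.

For $J\in M_n(\Z)$, put $J_t(s)=g_t(s)Jg_t(s)^{-1}$; its $\rho$ is computed
with $E(s)$. Let $\epsilon_1=\epsilon/(16n)$. Call $(t,s)$
\emph{$\ell$-regular} if no nonzero $J\in M_n(\Z)$ satisfies
\[
\norm{J_t(s)}\le e^{\epsilon_1\ell},\qquad
\norm{J_t(s)e_0}\le e^{-\ell/(2n)}.
\]
For $R\in\N$ and $\ell\le ct/2$, let $B_R(t,\ell)$ be the set of $s$ such
that $(t,s)$ is $\ell$-regular and some $J\in M_n(\Z)$ satisfies
\begin{equation}\label{eq:J}
\norm{J_t(s)}\le R,\qquad e^{-\ell-n-1}<\rho(J_t(s))\le e^{-\ell}.
\end{equation}
For $\ell>ct/2$, let it be empty.

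\begin{lemma}\label{lem:Jsparse}
For each $R$, the family $B_R(t,\ell)$ is sparse.
\end{lemma}

\begin{proof}
Implied constants may now depend on $R$, and we may assume that $\ell$ is
large. Put $Q=e^{\epsilon_1\ell/3}$, and let $I'$ be an interval of length
$Qe^{\ell-nt}$. By a covering argument, it suffices to prove that
\[
\abs{(B_R(t,\ell)\cap I')^{(t)}}\ll Q^{-1/2}\abs{I'}.
\]
Fix $s_0\in B_R(t,\ell)\cap I'$ and put $E=E(s_0)$. Suppose that $J$
satisfies \eqref{eq:J} at some $s\in I'$. Consider the polynomial
\[
X(\sigma)=\exp(\sigma E)J_t(s_0)\exp(-\sigma E),\qquad
\abs\sigma\le2Qe^\ell,
\]
which has degree at most $2$. At $\sigma_1=e^{nt}(s-s_0)$,
Lemma~\ref{lem:local} gives $\norm{X(\sigma_1)}\ll1$ and
$\rho(X(\sigma_1))\asymp e^{-\ell}$. Expanding about $\sigma_1$, we obtain
\[
Q\ll\sup_\sigma\norm{X(\sigma)}\ll Q^2.
\]
So the set on which $\norm{X(\sigma)}\ll1$ has relative measure
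$O(Q^{-1/2})$. This set contains the unit neighbourhood of every possible
$\sigma_1$. It remains to show that only $O(1)$ matrices $J$ occur.

By \eqref{eq:J}, the characteristic polynomial $\chi$ of $J$ belongs to a
finite set depending on $R$. The block $y$ of $X(\sigma)$ is constant in
$\sigma$, so it is $O(e^{-\ell})$. Hence the entry $x$ of $X(0)$ satisfies
$\abs{\chi(x)}\ll Q^{2n}e^{-\ell}$. For some root $\zeta$ of $\chi$ we then
have
\[
\norm{X(0)e_0-\zeta e_0}\ll Q^2e^{-\ell/n}.
\]
If two different matrices $J$ had the same $\zeta$, their difference would
contradict the $\ell$-regularity of $(t,s_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It is enough to obtain $\mu\ge(1-3\delta)\mu_G$ for $0<\delta<1$. Take
$\eta$ from Corollary~\ref{cor:vectors}, and put
$\eta_1=\min(\eta/(3n),\epsilon_1c/4)$. Suppose that $\xi=\phi(s)$ is not
arithmetic and that $\omega(\xi)<k+\eta_1/n^2$. By Lemma~\ref{lem:Dani},
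\begin{equation}\label{eq:sys}
\sys(t)\ge e^{-\eta_1t}\quad\text{for all large }t.
\end{equation}
We discard the null sets of Propositions~\ref{prop:promote},
\ref{prop:invariant} and~\ref{prop:mass}, and those of
Corollary~\ref{cor:sparse} for the families $B_R$. Let $\mu$ be a limit
measure. By Corollary~\ref{cor:vectors} and Proposition~\ref{prop:mass}, its
mass is at least $1-\delta$. By Proposition~\ref{prop:promote}, there are
$\ell_0$ and a set $\cN\subset\N$ of upper density at most $2\delta$ such
that no $t\notin\cN$ is resonant at any level in $[\ell_0,\eta t]$.

\emph{Step 1. Let $t$ and $\ell\le ct/2$ be large. If $t\notin\cN$ or
$\ell\ge ct/4$, then $(t,s)$ is $\ell$-regular.}

In both cases $\sys(t)\ge e^{-2\epsilon_1\ell}$: in the first because there
is no resonance at level $\ell_0$, and in the second by \eqref{eq:sys}. So
the dual of $g_t\Z^n$ has a basis of vectors of length
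$O(e^{2\epsilon_1\ell})$. Suppose that $J$ violates regularity. Composing a
suitable basis vector with $J_t$ gives a nonzero vector $f$ of the dual
lattice with
\[
\norm f<e^{\epsilon\ell'},\qquad\abs{f(e_0)}<e^{-\ell'},\qquad
\text{where }\ell'=\lfloor\ell/(4n)\rfloor.
\]
In both cases this forces $\ell'>\eta t$. But then
$\norm{a_{-\ell'/n}f}\le2e^{-\ell'/(2n)}$, which contradicts
\eqref{eq:sys} at time $t-\ell'/n$.

\emph{Step 2. Fix $R$. For large $t\in\N$, no non-scalar $J\in M_n(\Z)$ has
$\norm{J_t}\le R$ and $\rho(J_t)\le e^{-ct/2}$.}

Suppose that such $J$ exist for a sequence $t\to\infty$. Let $y_0$ be the
lower left block of $J_0$, and put $t_0=n^{-1}\log\max(1,\norm{y_0})$. Since
$e^{-nt}\norm{y_0}\ll\rho(J_t)$, we have $t_0\le t$. Moreover
$\norm{J_\tau}\le R+1$ for $t_0\le\tau\le t$.

If $t_0$ is bounded along a subsequence, then $J$ ranges over a finite set,
so one $J$ occurs for infinitely many $t$. The upper right block of its
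$J_0$ must vanish. This says that $(1,\xi)$ is an eigenvector of $J$, which
was excluded.

Hence $t_0\to\infty$. At $\tau=\lceil t_0\rceil$ we have
$\rho(J_\tau)\gg1$. Let $\tau\le t$ be the first later integer with
$\rho(J_\tau)\le e^{-c\tau/2}$, and put $\ell=\lfloor c\tau/2\rfloor$. Then
$\rho(J_\tau)>e^{-\ell-n-1}$. By Step~1, $s\in B_{R+1}(\tau,\ell)$. As
$\tau\to\infty$ and $\ell>\tau^{1/3}$, this contradicts
Corollary~\ref{cor:sparse}.

\emph{Step 3. Conclusion.}
Fix $R$ and a large $\ell_1$. Consider the large $t\in\N$ at which some
non-scalar $J$ has $\norm{J_t}\le R$ and $\rho(J_t)\le e^{-\ell_1}$. By
Steps~1 and~2, either $t\in\cN$, or $s\in B_R(t,\ell)$ for some
$\ell\ge\ell_1$. By Corollary~\ref{cor:sparse}, these times have upper
density at most $2\delta+o(1)$ as $\ell_1\to\infty$. The same bound
therefore holds for the $\mu$-measure of the open set of $g\Gamma$ for
which some non-scalar $J\in M_n(\Z)$ satisfies
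\[
\norm{gJg^{-1}}<e^{-n}R,\qquad\rho(gJg^{-1})<e^{-\ell_1-n}.
\]
Let $\ell_1\to\infty$ and then $R\to\infty$. Lemma~\ref{lem:field} gives
$\mu(S_E)\le2\delta$, and \eqref{eq:Ratner} gives $\mu\ge(1-3\delta)\mu_G$.
The last assertion of the theorem follows by letting $\delta\to0$ along a
sequence.
\end{proof}

\section{A counterexample of class $C^1$}

We prove Theorem~\ref{thm:C1} by passing repeatedly from one rational line
to another, as in Khintchine's construction of singular vectors
\cite{Khin}. A Lipschitz function agrees with a $C^1$ function outside a
set of arbitrarily small measure \cite[3.1.16]{Federer}. So it suffices to
construct a Lipschitz $f$.

An integer vector $w=(q,p_1,p_2)$ with $q>0$ represents the point
$(p_1/q,p_2/q)$. A \emph{segment} $[w,w']$ joins two such points for which
$v=w\times w'=(v^0,v^1,v^2)$ is primitive and $H=\abs{v^2}>0$. It lies on
the line $v\cdot(1,x,y)=0$. Its projection to the $x$-axis, called its
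\emph{base}, has length $H/(qq')$. Put $Q=\max(q,q')$.

At stage $j$ we have a piecewise linear function $f_j$, whose graph
contains finitely many chosen segments. Their bases do not overlap, and
each satisfies $H^2\le Q\ll j^2H^2$. We start at a large $j=j_0$, with
$f_{j_0}=0$ and the segment $[(1,0,0),(1,1,0)]$. All implied constants are
absolute.

\subsection{Subdividing a segment}
Let $[w,w']$ be a segment of stage $j$, with $q\le q'=Q$. The segments
$[w'+hw,w'+(h+1)w]$, $0\le h\le j^2Q/q$, cover all of its base except a
proportion at most $j^{-2}$. On each of them we run the continued fraction
algorithm, with
\[
w_{-1}=w,\qquad w_0=w'+hw,\qquad w_{i+1}=b_{i+1}w_i+w_{i-1}.
\]
The cylinder of order $i$ is $[w_i,w_i+w_{i-1}]$. For an integer $A\ge1$,
its part on which $b_{i+1}\ge A$ is $[w_i,Aw_i+w_{i-1}]$. This part has
relative length
\[
\frac{q_i+q_{i-1}}{Aq_i+q_{i-1}}\in[1/A,2/A].
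\]
Stop at the first $i\ge j^7$ with $b_{i+1}\ge j^6$. Discard the points for
which $i>2j^7$ or $\max(b_1,\dots,b_i)\ge j^{10}$. Their proportion is at
most $e^{-j}+4j^{-3}$. There remain finitely many subsegments. Each has an
endpoint $w_*=w_i$, with first coordinate $q_*$, and a base of length $r$,
where
\begin{equation}\label{eq:sub}
r\asymp\frac H{j^6q_*^2},\qquad j^7\ll\log(q_*/Q)\ll j^7\log j.
\end{equation}

\subsection{Turning a subsegment}
Complete $v$ to a basis $v,v'$ of the integer vectors orthogonal to $w_*$.
Let $H'$ be the absolute value of the last coordinate of $v'$. Since
$H^2\le q_*$, we can add a multiple of $v$ to $v'$ and arrange that
\begin{equation}\label{eq:H}
j^4q_*/H\le H'\le2j^4q_*/H.
\end{equation}
As $v\times v'=\pm w_*$, the slopes of the two lines differ by
$q_*/(HH')\le j^{-4}$.

Now complete $w_*$ to a basis $w_*,w''$ of the integer vectors orthogonal
to $v'$, so that $[w_*,w'']$ extends to the same side as the subsegment.
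The first coordinate $q''$ can be changed by multiples of $q_*$. Take the
least positive value for which $H'/(q_*q'')\le(1-j^{-2})r$. By
\eqref{eq:sub} and \eqref{eq:H}, $q''\asymp j^2H'^2$ and
$q''\gg j^6q_*$. So the new base has length $(1-O(j^{-2}))r$, and
$[w_*,w'']$ is admissible as a segment of stage $j+1$.

Let $f_{j+1}$ follow this segment over its base, and return linearly to
$f_j$ over the rest of the base of the subsegment. Do this for every
subsegment, and put $f_{j+1}=f_j$ elsewhere. The Lipschitz constant of
$f_{j+1}-f_j$ is $O(j^{-2})$, and so is the proportion of length lost at
this stage. For large $j_0$, all slopes are therefore at most $1$ in
absolute value, $f_j$ converges to a Lipschitz function $f$, and the set of
$s$ lying in the interior of a base at every stage has measure at least
$1/2$.

\subsection{Diophantine properties}
Take such an $s$, and put $\xi=(s,f(s))$. Let $v_j$, $H_j$ and $r_j$ be the
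corresponding data at stage $j$. The $r_j$ decrease at least geometrically,
so $\abs{f(s)-f_j(s)}\ll j^{-4}r_j$. By \eqref{eq:sub} and \eqref{eq:H},
\begin{equation}\label{eq:sing}
\abs{v_j\cdot(1,\xi)}\ll j^{-2}H_{j+1}^{-2},\qquad
j^7\ll\log(H_{j+1}/H_j)\ll j^7\log j.
\end{equation}
Fix $\kappa>0$. For large $j$, the vector $v_j$ solves (A) whenever
$H_j\le\kappa N\le H_{j+1}$. Hence (A) is soluble for all large $N$.

By \eqref{eq:sing}, $\log H_{j+1}/\log H_j\to1$. Any three consecutive
$v_j$ are linearly independent, because successive turning points have
different denominators. Fix $\gamma>0$. Let $z\in\Z^3$ have large norm $h$,
and choose $j$ with $h^{1+\gamma}\le H_j\le h^{1+2\gamma}$. Together with
two of $v_{j-1},v_j,v_{j+1}$, the vector $z$ has nonzero determinant.
Therefore
\[
1\ll\abs{z\cdot(1,\xi)}\,H_j^{2+o(1)}+h\,H_j^{-1+o(1)}.
\]
The last term tends to $0$, so $\omega(\xi)\le2+4\gamma$. Thus
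$\omega(\xi)=2$. \qed

\end{document}
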